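\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Concave obstacles for nonlinear energies]{Concave obstacles for nonlinear variational energies:\\ the free boundary is a smooth sphere in every dimension}
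\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the obstacle problem for $\int F(\nabla v)$ on a bounded convex domain of $\Rn$, $n\ge3$, with zero boundary values and a smooth obstacle with negative definite Hessian. For every smooth elliptic integrand, including the area, and for the $p$-Dirichlet energies, we prove that the free boundary has no singular points and that the coincidence set is diffeomorphic to a closed ball. This extends to all dimensions the planar theorems of Lewy--Stampacchia and of Kinderlehrer. The main tool is a minimum principle for solutions of quasilinear equations whose Hessian has exactly one positive eigenvalue.

For an arbitrary strictly convex integrand and an arbitrary Lipschitz concave obstacle, we deduce that the coincidence set is a decreasing intersection of smooth balls. In particular it is connected.
\end{abstract}

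\maketitle

\section{Introduction}

The oldest results on the free boundary in the obstacle problem concern a membrane, or a soap film, attached to a plane convex curve and pushed up by a convex body. They describe the coincidence set completely, but their proofs are two-dimensional. The later theory, for which we refer to \cite{KS,PSU}, works in every dimension, but it is local and allows singular points.

Let $\Om\subset\Rn$ be bounded, open and convex, and let $\psi$ be a concave function which is negative on $\de\Om$ and positive somewhere in $\Om$. Set
\[
\K_\psi:=\{v\in\Lip(\overline\Om):\ v\ge\psi\text{ in }\Om,\ v=0\text{ on }\de\Om\}.
\]
Given a strictly convex $F:\Rn\to\R$, we consider the solution $u$ of
\begin{equation}\label{e:pb}
\min_{v\in\K_\psi}\int_\Om F(\nabla v)\,dx,
\end{equation}
its \emph{coincidence set} $\Lambda:=\{u=\psi\}$ and its \emph{free boundary} $\Gamma:=\de\Lambda$. The model integrands are $|\xi|^2$, $\sqrt{1+|\xi|^2}$ and $|\xi|^p$ with $1<p<\infty$.

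By the work of Caffarelli \cite{Ca77,Ca98}, Weiss \cite{We} and Monneau \cite{Mo}, extended to general nondegenerate energies by Focardi, Geraci and Spadaro \cite{FGS17} on the basis of \cite{FGS15}, $\Gamma$ is a hypersurface outside a closed set $\Sing(u)$ of singular points. That set can be very wild for superharmonic obstacles \cite{Sc}. Concavity does not help at the local level: the harmonic function $\frac n2x_n^2-\frac12|x|^2$ touches the obstacle $-\frac12|x|^2$ along a hyperplane of singular points. For the Laplacian, singular points are known to be absent for almost every member of a monotone family of solutions if $n=2$ \cite{Mo}, $n\le4$ \cite{FRS} and $n=5$ \cite{Kim}. Such results give no information on a prescribed solution.

For problem \eqref{e:pb} in the plane much more is true. Lewy and Stampacchia \cite{LS} proved in 1969 that, for the Dirichlet energy and a strictly concave analytic obstacle, $\Gamma$ is an analytic Jordan curve. Kinderlehrer \cite{Ki73} proved the corresponding theorem for minimal surfaces; see also \cite[Section~4]{Ki78} and \cite[Chapter~V]{KS}. For $n\ge3$ the results we are aware of need additional structure of the data, which forces $\Lambda$ to be star-shaped \cite{Sa} or convex \cite{CS}. In general $\Lambda$ is not convex (cf.\ the discussion in \cite{BCGM}). To our knowledge, even the connectedness of $\Lambda$ in problem \eqref{e:pb} has not appeared in the literature for $n\geq3$.

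In this paper we remove the restriction on the dimension. Theorem~\ref{t:main} states that, \emph{if $\psi$ is smooth with $D^2\psi<0$ and $F$ belongs to a class containing all smooth elliptic integrands and all powers $|\xi|^p$, then $\Sing(u)=\emptyset$ and $\Lambda$ is diffeomorphic to a closed ball}. No genericity or symmetry is assumed, and $\de\Om$ need not be smooth. Without any smoothness of $F$ and $\psi$ we still obtain that $\Lambda$ is a decreasing intersection of smooth balls (cf.\ Theorem~\ref{t:cell}).

As in \cite{LS,Ki73}, we study the gradient map. Its decisive property is the inclusion
\begin{equation}\label{e:incl}
\nabla u(\Om)\subset\nabla\psi(\Lambda).
\end{equation}
It says that $(\nabla\psi)^{-1}\circ\nabla u$ retracts $\Om$ onto $\Lambda$, and we show that such a retraction is incompatible with singular points. The inclusion follows from a degree count if $\det D^2u$ has the sign $(-1)^{n-1}$ outside $\Lambda$. In the plane the equation itself gives $\det D^2u\le0$, while for $n\ge3$ it gives no sign. We prove, by deforming the data to radial ones, that $D^2u$ has $n-1$ negative eigenvalues outside $\Lambda$. The deformation is kept going by two facts: this signature excludes singular points, and at regular points the signature is automatic and stable.

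It remains to prevent the Hessian from degenerating in the interior. For harmonic functions this is the content of theorems of Lewy \cite{Le} in $\R^3$ and of Gleason and Wolff \cite{GW} in $\Rn$. Lewy's theorem has recently been extended to quasilinear equations in $\R^3$ \cite{LLM,LiuShi}. Proposition~\ref{p:super} below is a quantitative principle of this kind for all elliptic integrands and all $n\ge3$. Combining a constant rank theorem with a deformation goes back to \cite{CF,KL}. The theorems of Lewy and Gleason--Wolff have been used to study the torsion function of the half-Laplacian in \cite{Ku,LiShi}.

Section~\ref{s:prel} collects the notation and the local theory. In Section~\ref{s:ell} we prove the minimum principle, analyze the gradient map and establish Theorem~\ref{t:main}. Section~\ref{s:cvx} deals with general strictly convex energies and with thin obstacles.

\section{Preliminaries}\label{s:prel}

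Throughout, $n\ge3$. For symmetric matrices we write $A:B=\tr(AB)$ and $A(e,e')=Ae\cdot e'$. A symmetric matrix is \emph{Lorentzian} if it has $n-1$ negative eigenvalues and a positive one. If $A>0$ and $A:U=0$, then $U$ is Lorentzian as soon as it is negative definite on some hyperplane. Positive constants $c$, $C$ may change from line to line.

The triple $(F,\Om,\psi)$ is always assumed to satisfy
\begin{itemize}
\item[(H1)] $F:\Rn\to\R$ is strictly convex; $\Om$ is bounded, open and convex; $\psi:\Rn\to\R$ is concave, negative on $\de\Om$ and positive somewhere in $\Om$.
\end{itemize}
Every Lipschitz concave function on $\overline\Om$ has a concave extension to $\Rn$, so nothing is lost by defining $\psi$ everywhere. By concavity, $\psi\le\max_{\de\Om}\psi<0$ outside $\Om$. Functions in $\K_\psi$ are extended by zero. We set
\[
w:=u-\psi,\qquad N:=\Om\setminus\Lambda .
\]

A triple is \emph{smooth} if $F,\psi\in C^\infty(\Rn)$, $D^2F>0$, $D^2\psi<0$, and $\de\Om$ is smooth with positive principal curvatures. Triples $(F_k,\Om_k,\psi_k)$ \emph{converge} if the functions converge locally uniformly and the domains converge in the Hausdorff distance. The associated objects are denoted by $u_k$, $w_k$, $\Lambda_k$, and so on. Every triple is the limit of the smooth triples given, for large $k$, by
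\begin{equation}\label{e:approx}
F_k:=F*\eta_k+|\xi|^2/k,\qquad \psi_k:=\psi*\eta_k-|x|^2/k,\qquad\Om_k\supset\Om,
\end{equation}
where the $\eta_k$ are standard mollifiers and the $\Om_k$ are smooth uniformly convex domains tending to $\Om$.

For a smooth triple the following facts are classical (cf.\ \cite[Chapter~IV]{KS} and \cite[Section~3]{FGS17}). Problem \eqref{e:pb} has a unique solution, and comparison with affine functions and with translates gives
\[
0\le u\le\max\psi,\qquad\Lip u\le\Lip(\psi|_{\Om}).
\]
In particular $F$ may be modified outside a ball so as to be uniformly convex with quadratic growth. Moreover, $u$ is positive in $\Om$, belongs to $C^{1,1}_{loc}(\Om)$, and is smooth in $N\cup\de\Om$. With $A:=D^2F(\nabla u)$ and $f:=-A:D^2\psi>0$, we have almost everywhere
\begin{equation}\label{e:pde}
\dv\nabla F(\nabla u)=A:D^2u=-f\chi_\Lambda,\qquad A:D^2w=f\chi_N .
\end{equation}

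\begin{lemma}\label{l:conv}
Under {\rm(H1)} problem \eqref{e:pb} has a unique solution $u$. If smooth triples converge to $(F,\Om,\psi)$, then $u_k\to u$ uniformly.
\end{lemma}

\begin{proof}
Uniqueness follows from strict convexity. Given smooth triples converging to $(F,\Om,\psi)$, the $u_k$ are equi-Lipschitz, so a subsequence converges uniformly to some $u\in\K_\psi$. It suffices to show that $u$ is a minimizer.

Let $v\in\K_\psi$, let $B$ be a ball containing all the domains, and let $0\le\chi\in C_c^\infty(\Om)$ equal $1$ near $\{\psi\ge0\}$. For $\delta>0$, the function $v_\delta:=(v-\delta)^++2\delta\chi$ is admissible for the $k$-th problem if $k$ is large. Lower semicontinuity gives $\int_BF(\nabla u)\le\int_BF(\nabla v_\delta)$, and the right-hand side tends to $\int_BF(\nabla v^+)$ as $\delta\to0$. Finally $\int_BF(\nabla v^+)\le\int_BF(\nabla v)$ by Jensen's inequality on $\{v<0\}$, where $\nabla v$ has zero integral.
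\end{proof}

We say that smooth triples converge \emph{regularly} on an open set $O\subset\Om$ if they converge and, in addition,
\begin{itemize}
\item $\psi_k\to\psi$ in $C^\infty_{loc}(O)$, and $D^2\psi<0$ in $O$;
\item for each $O'\Subset O$ there is a compact set $G$ such that $\nabla u_k(O')\subset G$ for large $k$, $F_k\to F$ smoothly near $G$, and $D^2F>0$ on $G$.
\end{itemize}
In this case the usual estimates hold locally in $O$, uniformly in $k$. Indeed, the matrices $A_k$ are uniformly elliptic and $c\le f_k\le C$. The De Giorgi--Nash theorem, applied to the derivatives of the first equation in \eqref{e:pde}, bounds $u_k$ in $C^{1,\alpha}$. Harnack's inequality, applied to the second, gives $w_k\le C\dist(\cdot,\Lambda_k)^2$, and Schauder estimates then bound $D^2u_k$. Hence $u\in C^{1,1}_{loc}(O)$, and $u_k\to u$ in $C^1_{loc}(O)$ and in $C^\infty_{loc}(O\cap N)$. The maximum principle for $w_k-c|\cdot-x|^2$ gives the nondegeneracy estimate
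\begin{equation}\label{e:nondeg}
\sup_{B_r(x)}w_k\ge c\,r^2\qquad\text{if }x\in\overline{N_k}\text{ and }B_r(x)\subset O'.
\end{equation}
In particular, each compact subset of $O\cap\inter\Lambda$ lies in $\Lambda_k$ for large $k$.

We use the local theory of the free boundary in the following form.

\begin{theorem}[\cite{Ca77,Ca98,FGS15,FGS17}]\label{t:dich}
Let $x_0\in\Gamma$. Suppose that $u$ is $C^{1,1}$ and $\psi$ is smooth near $x_0$, that $F$ is smooth near $\nabla\psi(x_0)$, and that
\[
A_0:=D^2F(\nabla\psi(x_0))>0,\qquad f_0:=-A_0:D^2\psi(x_0)>0.
\]
Then, as $r\to0$, the functions $r^{-2}w(x_0+rx)$ converge in $C^1_{loc}(\Rn)$ to one of the following:
\begin{itemize}
\item[(i)] $\frac\gamma2\big((x\cdot\nu)^+\big)^2$, with $|\nu|=1$ and $\gamma A_0(\nu,\nu)=f_0$. In this case $x_0\in\Reg(u)$, all nearby points of $\Gamma$ are regular, and near $x_0$ the set $\Lambda$ is the subgraph of a $C^{1,\beta}$ function in the direction $\nu$.
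\item[(ii)] $\frac12P(x,x)$, with $P\ge0$ and $A_0:P=f_0$. In this case $x_0\in\Sing(u)$.
\end{itemize}
\end{theorem}

We also need the stability of regular points. We include the proof, which is the standard directional monotonicity argument (cf.\ \cite[Chapter~4]{PSU}).

\begin{lemma}\label{l:stab}
Let smooth triples converge regularly on $O$, and let $x_0\in O\cap\Reg(u)$, with $\nu$ and $\gamma$ as above.
\begin{itemize}
\item[(i)] For each $\delta\in(0,1)$ there is $r>0$ such that, for large $k$, $\de_ew_k\ge0$ in $B_r(x_0)$ for all unit vectors $e$ with $e\cdot\nu\ge\delta$.
\item[(ii)] If $x_k\in N_k$ and $x_k\to x_0$, then $D^2u_k(x_k)$ tends to the Lorentzian matrix $D^2\psi(x_0)+\gamma\,\nu\otimes\nu$. So does $D^2u(x)$ as $N\ni x\to x_0$, and $\Gamma$ is $C^\infty$ near $x_0$.
\item[(iii)] If $\Gamma\subset O$ and $\Sing(u)=\Sing(u_k)=\emptyset$, then $\Lambda_k$ is diffeomorphic to $\Lambda$ for large $k$.
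\end{itemize}
\end{lemma}

\begin{proof}
(i) In $N_k$, near $x_0$, we have $A_k:D^2w_k\ge c$. Differentiating the equation and using the $C^{1,1}$ bound, we also have $|A_k:D^2\de_ew_k|\le C$. Set $g_k:=r\delta^{-1}\de_ew_k-w_k$. There is $\eps>0$ such that, for all small $r$ and all $y$,
\[
A_k:D^2\big(g_k+\eps|x-y|^2\big)<0\qquad\text{in }N_k\cap B_{2r}(x_0).
\]
The blow-up $w_0:=\frac\gamma2((x\cdot\nu)^+)^2$ satisfies $\delta^{-1}\de_ew_0-w_0\ge0$ in $B_2$. Hence $g_k\ge-\eps r^2$ in $B_{2r}(x_0)$ if we take first $r$ small and then $k$ large. For $y\in N_k\cap B_r(x_0)$, the function $g_k+\eps|x-y|^2$ is therefore nonnegative on the boundary of $N_k\cap B_r(y)$. By the minimum principle $g_k(y)\ge0$, and (i) follows.

(ii) Since $x_0$ is a limit of interior points of $\Lambda$, we have $d_k:=\dist(x_k,\Lambda_k)\to0$. Let $z_k\in\Gamma_k$ realize this distance. Along a subsequence, $(x_k-z_k)/d_k\to p$ and $d_k^{-2}w_k(z_k+d_k\,\cdot)\to w_\infty$ in $C^1_{loc}(\Rn)$. The limit is nonnegative, vanishes at $0$, and solves $A_0:D^2w_\infty=f_0$ in $\{w_\infty>0\}$ and in $B_1(p)$. By Schauder estimates the convergence is in $C^2$ near $p$.

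Since $\delta$ is arbitrary in (i), $w_\infty$ is a nondecreasing function of $x\cdot\nu$. By \eqref{e:nondeg} it is positive for $x\cdot\nu>0$. Thus $w_\infty=w_0$ and $p=\nu$, and so $D^2w_k(x_k)\to\gamma\,\nu\otimes\nu$. The matrix $U:=D^2\psi(x_0)+\gamma\,\nu\otimes\nu$ is negative definite on $\nu^\perp$ and satisfies $A_0:U=0$, so it is Lorentzian.

The assertion on $D^2u$ follows by a diagonal argument. It holds at all regular points, so $w$ is $C^2$ up to $\Gamma$ near $x_0$ from the side of $N$. The theorem of Kinderlehrer and Nirenberg \cite[Theorem~1]{KN} then shows that $\Gamma$ is $C^\infty$ there, and analytic if $F$ and $\psi$ are.

(iii) Cover $\Gamma$ by finitely many balls given by (i) with $\delta=\frac12$, so small that the outer normal of $\Lambda$ satisfies $\nu(z)\cdot\nu(x_0)>\frac34$ in the doubled balls. Take a thin tubular neighborhood $T$ of $\Gamma$, compactly contained in their union. For large $k$, the function $w_k$ is positive outside $\Lambda\cup T$ and vanishes on the inner boundary of $T$. Being a subsolution, it vanishes on $\Lambda\setminus T$.

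By (i), $w_k$ is nondecreasing in an open cone of directions around each normal segment of $T$. Hence each of these segments meets the smooth hypersurface $\Gamma_k$ exactly once, and transversally. So $\Gamma_k$ is a smooth normal graph over $\Gamma$, which proves (iii).
\end{proof}

\section{Elliptic energies}\label{s:ell}

The main theorem is proved under (H1) and the following hypotheses:
\begin{itemize}
\item[(H2)] $F$ is smooth with $D^2F>0$ in $\Rn\setminus\{0\}$, and there is $\kappa>0$ such that $D^2F(\xi)\ge\kappa\,\Delta F(\xi)\,I$ for $0<|\xi|\le1$;
\item[(H3)] $\psi\in C^\infty(\Om)$ and $D^2\psi<0$ in $\Om$.
\end{itemize}
Condition (H2) holds for every $F\in C^\infty(\Rn)$ with $D^2F>0$, whatever its growth at infinity. It also holds for $|\xi|^p$, $1<p<\infty$.

\subsection{Solutions with Lorentzian Hessian}

In this subsection there is no obstacle. Let $G\subset\Rn$ be compact, and let $F$ be smooth near $G$ with $D^2F>0$ on $G$. Let $u$ be a smooth solution, in an open set, of
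\begin{equation}\label{e:free}
A:D^2u=0,\qquad A:=D^2F(\nabla u),\qquad\nabla u\in G.
\end{equation}
We denote by $\cL v:=\dv(A\nabla v)$ the linearized operator, and by $-\mu$ the second largest eigenvalue of $A^{1/2}D^2u\,A^{1/2}$. The function $\mu$ is continuous, and it is positive exactly where $D^2u$ is Lorentzian.

\begin{proposition}\label{p:super}
There are $\theta,M>0$, depending only on $n$ and on upper bounds on $G$ for $|\xi|$, $|(D^2F)^{-1}|$, $|D^2F|$, $|D^3F|$ and $|D^4F|$, with the following property. If $u$ solves \eqref{e:free} and $D^2u$ is everywhere Lorentzian, then
\[
h:=\big(\mu\,e^{-M|\nabla u|^2}\big)^\theta
\]
satisfies $\cL h\le0$ in the viscosity sense.
\end{proposition}

The proof rests on an algebraic inequality. This is where $n\ge3$ is needed.

\begin{lemma}\label{l:alg}
Let $\lambda_1=-\mu<0$, let $\lambda_j\le-\mu$ for $2\le j\le n-1$, and let $\sum_{j=1}^n\lambda_j=0$. For an array $s=(s_{jk})_{j,k=1}^n$ set
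\[
q(s):=-\frac2\mu\sum_{j,k}\lambda_js_{jk}^2+2\sum_{j\ge2}\sum_k\Big(1-\frac\mu{\lambda_j}\Big)s_{jk}^2-\sum_ks_{1k}^2 .
\]
If the matrix $B_{jk}:=\lambda_js_{jk}$ is symmetric and trace free, then $q(s)\ge c(n)|s|^2$.
\end{lemma}

\begin{proof}
Put $t:=\mu/\lambda_n$. Then $0<t\le\frac1{n-1}\le\frac12$, so that $2(1-\mu/\lambda_j)\ge1$ for all $j\ge2$. We first collect, for each pair $j<k$, the terms containing $s_{jk}$ and $s_{kj}$.

If $j\ge2$, the first sum contributes $-\frac2\mu B_{jk}^2(\lambda_j^{-1}+\lambda_k^{-1})$, which is nonnegative because $\lambda_n\ge|\lambda_j|$. The total contribution is thus at least $s_{jk}^2+s_{kj}^2$. If $j=1$ and $k<n$, the coefficient of $s_{1k}^2$ is $1$ and that of $s_{k1}^2$ is at least $4$. If $j=1$ and $k=n$, then $s_{n1}=-ts_{1n}$, and the contribution is
\[
(1-2t+2t^2-2t^3)\,s_{1n}^2\ge\tfrac14s_{1n}^2\ge\tfrac15\big(s_{1n}^2+s_{n1}^2\big),
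\]
since the polynomial is decreasing in $t$.

It remains to treat the diagonal entries $d_j:=s_{jj}$. Put $m_j:=-\lambda_j/\mu\ge1$ for $j<n$. From $\sum\lambda_j=0$ and $\sum\lambda_jd_j=0$ we get
\[
-\frac2\mu\sum_j\lambda_jd_j^2=2\sum_{j<n}m_j(d_j-d_n)^2 .
\]
Since $2(d_1-d_n)^2-d_1^2=(d_1-2d_n)^2-2d_n^2$, the diagonal contribution is at least
\begin{equation}\label{e:diag}
(d_1-2d_n)^2-d_n^2+\sum_{j=2}^{n-1}R_j,\qquad R_j:=2m_j(d_j-d_n)^2+\Big(2+\frac2{m_j}\Big)d_j^2 .
\end{equation}
By the Cauchy--Schwarz inequality,
\[
d_n^2\le\Big(\frac1{2m_2}+\frac{m_2}{2m_2+2}\Big)R_2=\Big(\frac12+\frac1{2m_2(m_2+1)}\Big)R_2\le\frac34R_2 .
\]
Hence \eqref{e:diag} is at least $(d_1-2d_n)^2+\frac14\sum R_j$. As $R_j\ge2d_j^2$ and $R_2\ge d_n^2$, this controls $\sum_{j=1}^nd_j^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:super}]
Write $U:=D^2u$ and $W:=U^{-1}$. Since $U$ is Lorentzian,
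\begin{equation}\label{e:ray}
\frac1\mu=\max_{e\ne0}\frac{-W(e,e)}{A(e,e)} .
\end{equation}
Fix a point, say the origin. We shall construct a smooth function $\tilde h\ge h$ near $0$ such that $\tilde h(0)=h(0)$ and $\cL\tilde h(0)\le0$. This implies the claim, since a function touching $h$ from below at $0$ also touches $\tilde h$ from below.

Both $\mu$ and $\cL$ are invariant under linear changes of variables, with $F$ transformed accordingly. After such a change, of controlled distortion, we may assume that $A(0)=I$ and $U(0)=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$, where the $\lambda_j$ are as in Lemma~\ref{l:alg} and $-\lambda_1=\mu_0:=\mu(0)$. Set
\[
\lambda:=\lambda_n=\max_j|\lambda_j|,\qquad B_{jk}:=u_{1jk}(0),\qquad s_{jk}:=B_{jk}/\lambda_j ,
\]
so that $|B|\le\lambda|s|$. Subscripts on $u$ and $F$ denote derivatives.

\emph{Step 1: the differentiated equation.} With summation over $k,l,p,m$, two differentiations of \eqref{e:free} give $\cL u_i=0$ and
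\[
\cL u_{11}=-2F_{klp}\,u_{p1}u_{1kl}-F_{klpm}\,u_{p1}u_{m1}u_{kl}.
\]
Here $\cL v=F_{kl}v_{kl}+F_{klp}u_{kl}v_p$. At the origin we therefore have
\begin{equation}\label{e:err}
\tr B=O(\mu_0\lambda),\qquad\cL u_{11}=\mu_0\,O(\lambda|s|+\lambda^2),\qquad\nabla A=O(\lambda),\qquad\cL A=O(\lambda^2).
\end{equation}
In the last relation the third derivatives of $u$ drop out because $\cL u_i=0$.

Let $S:=\mu_0W+A$. Then $S(0)=\mathrm{diag}(1+\mu_0/\lambda_j)$, and in particular $S(0)e_1=0$. At the origin,
\[
\de_kW=-W(\de_kU)W,\qquad\cL W=2\sum_kW(\de_kU)W(\de_kU)W-W(\cL U)W.
\]
Together with \eqref{e:err}, these identities give
\begin{equation}\label{e:S}
(\de_kS)_{1j}=s_{jk}+O(\lambda),\qquad(\cL S)_{11}=\frac2{\mu_0}\sum_{j,k}\lambda_js_{jk}^2+O(\lambda|s|+\lambda^2).
\end{equation}

\emph{Step 2: the test field.} Define
\[
e(x):=e_1-\sum_{j\ge2}\sum_ks_{jk}\,x_k\,e_j,\qquad E:=-S(e,e),\qquad\zeta:=-\mu_0\frac{W(e,e)}{A(e,e)}=1+\frac E{A(e,e)} .
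\]
By \eqref{e:ray} we have $0<\zeta\le\mu_0/\mu$ near $0$, and $\zeta(0)=1$. Since $S(0)e_1=0$, formula \eqref{e:S} gives, at the origin, $\de_kE=-s_{1k}+O(\lambda)$ and
\begin{align*}
\cL E&=-(\cL S)_{11}-4\sum_k(\de_kS)(e_1,\de_ke)-2\sum_kS(\de_ke,\de_ke)\\
&=-\frac2{\mu_0}\sum_{j,k}\lambda_js_{jk}^2+\sum_{j\ge2}\sum_k\Big(4-2\Big(1+\frac{\mu_0}{\lambda_j}\Big)\Big)s_{jk}^2+O(\lambda|s|+\lambda^2).
\end{align*}
At the origin we also have $E=0$, $A(e,e)=1$ and $\nabla(A(e,e))=O(\lambda)$, because $\de_ke\perp e_1$. Hence $\nabla\log\zeta=\nabla E$ there, and
\[
\cL\log\zeta=\cL E-2\nabla E\cdot\nabla\big(A(e,e)\big)-|\nabla E|^2=q(s)+O(\lambda|s|+\lambda^2).
\]

By \eqref{e:err}, the matrix $B$ becomes trace free if we change $s_{11}$ by $O(\lambda)$. This entry enters $q$ only through the term $s_{11}^2$, so $q$ changes by $O(\lambda|s|+\lambda^2)$. Lemma~\ref{l:alg} and Young's inequality now yield
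\begin{equation}\label{e:log}
\cL\log\zeta\ge c|s|^2-C\lambda^2,\qquad|\nabla\log\zeta|\le|s|+C\lambda\qquad\text{at }0.
\end{equation}

\emph{Step 3: conclusion.} We return to the original coordinates. At the origin,
\[
\cL|\nabla u|^2=2\sum_iA(\nabla u_i,\nabla u_i)\ge c\lambda^2,\qquad\big|\nabla|\nabla u|^2\big|\le C\lambda .
\]
Let $\phi:=\log(\zeta/\mu_0)+M|\nabla u|^2$. By \eqref{e:log} we can choose first $M$ large and then $\theta$ small so that
\[
\cL\phi\ge c|s|^2+\lambda^2\ge\theta A(\nabla\phi,\nabla\phi)\qquad\text{at }0.
\]
The function $\tilde h:=e^{-\theta\phi}$ has the required properties.
\end{proof}

\begin{corollary}\label{c:hur}
Let smooth triples converge regularly on a connected open set $V\subset N$, and let $D^2u_k$ be Lorentzian in $N_k$ for all $k$. If $D^2u$ is Lorentzian at one point of $V$, then it is Lorentzian in all of $V$.
\end{corollary}

\begin{proof}
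We have $\mu=\lim\mu_k\ge0$ in $V$. On a ball $B\Subset V$, Proposition~\ref{p:super} applies to $u_k$ for large $k$, with $\theta$ and $M$ independent of $k$. The functions $h_k$ and the coefficients of $\cL_k$ converge uniformly on $B$. Hence $h$ is a nonnegative viscosity supersolution of $\cL$ in $B$. By the strong minimum principle, $\{\mu=0\}$ is open as well as closed in $V$.
\end{proof}

\subsection{The gradient map}

We go back to the obstacle problem and set
\[
K:=\nabla\psi(\Lambda),\qquad\rho:=\frac{\max\psi}{\diam\Om}.
\]
If $|y|<\rho$, the function $u(x)-y\cdot x$ attains its maximum over $\overline\Om$ at an interior point. Thus, whenever $u\in C^1(\Om)$,
\begin{equation}\label{e:ball}
B_\rho\subset\nabla u(\Om).
\end{equation}

\begin{proposition}\label{p:deg}
Let the triple be smooth, and let $D^2u$ be Lorentzian in $N$. Then \eqref{e:incl} holds, $\nabla u$ is injective on $N$, and
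\begin{equation}\label{e:grad}
|\nabla u|\ge\frac u{\diam\Om}\qquad\text{in }N.
\end{equation}
\end{proposition}

\begin{proof}
By Hopf's lemma, $\nabla u=-|\nabla u|\nu_\Om\ne0$ on $\de\Om$, where $\nu_\Om$ is the outer normal. The Gauss map of $\de\Om$ is a diffeomorphism, so $\nabla u(\de\Om)$ is the boundary of the star-shaped open set
\[
K_0:=\{t\,\nabla u(x):\ x\in\de\Om,\ 0\le t<1\}.
\]
The degree $\deg(\nabla u,\Om,y)$ equals $(-1)^n$ for $y\in K_0$, and $0$ for $y\notin\overline{K_0}$.

The map $\nabla\psi$ is a diffeomorphism onto an open set, and $\nabla u=\nabla\psi$ on $\Lambda$. Hence $\nabla u(\Gamma)=\de K$. The set $\Sigma:=\de K\cup\de K_0$ is closed and nowhere dense. Let $y\notin\Sigma$. Its preimages lie in $\inter\Lambda$, where the Jacobian of $\nabla u$ has sign $(-1)^n$, or in $N$, where it has sign $(-1)^{n-1}$. There are $\chi_K(y)$ preimages of the first kind. If $m(y)$ is the number of those of the second kind, the degree formula reads
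\[
m(y)=\chi_K(y)-\chi_{K_0}(y).
\]

Thus each point of $\mathcal R:=\inter K\setminus\overline{K_0}$ has exactly one preimage in $N$, and $\nabla u(N)\setminus\Sigma=\mathcal R$. Since $\nabla u(N)$ is open and $\Sigma$ is nowhere dense, $\nabla u(N)$ is contained in the interior of $\overline{\mathcal R}$. As $\overline{\mathcal R}\subset K\setminus K_0$, that interior is $\mathcal R$. So $\nabla u:N\to\mathcal R$ is a diffeomorphism, which proves the first two claims.

Now let $x\in N$, $y:=\nabla u(x)$ and $d:=\diam\Om$. If $|y|\ge\rho$, then \eqref{e:grad} follows from $u\le\max\psi$. Otherwise let $t_0\in(0,1)$ be such that $t_0y\in\de K_0$. By \eqref{e:ball} and \eqref{e:incl} we have $B_\rho\subset\inter K$, so $ty\in\mathcal R$ for $t_0<t\le1$. Let $x(t)\in N$ be the preimage of $ty$, and set
\[
g(t):=u(x(t))-ty\cdot(x(t)-x).
\]
Then $g(1)=u(x)$ and $g'(t)=-y\cdot(x(t)-x)\le|y|d$. As $t\downarrow t_0$, the points $x(t)$ accumulate only on $\de\Om$, because $t_0y\notin\mathcal R\cup\de K=\nabla u(N\cup\Gamma)$. Hence $\limsup_{t\downarrow t_0}g(t)\le t_0|y|d$, and we conclude that $u(x)\le|y|d$.
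\end{proof}

\begin{proposition}\label{p:retr}
Assume {\rm(H1)} and {\rm(H3)}. Suppose that $u\in C^1(\Om)$, that Theorem~\ref{t:dich} applies at every point of $\Gamma$, and that \eqref{e:incl} holds. Then $\Sing(u)=\emptyset$, and $\nabla w\ne0$ in $N$.
\end{proposition}

\begin{proof}
The map $R:=(\nabla\psi)^{-1}\circ\nabla u$ is continuous from $\Om$ to $\Lambda$, and it is the identity on $\Lambda$. Hence $\Lambda$ is connected and $R\circ R=R$. By \eqref{e:ball}, $\Lambda$ is not a single point. If $\nabla w(x)=0$, then $x=R(x)\in\Lambda$, which proves the last claim.

Suppose that $x_0\in\Sing(u)$. Let $A_0$ and $P$ be as in Theorem~\ref{t:dich}, and put $H:=-D^2\psi(x_0)>0$. Since $\nabla w(x_0+x)=Px+o(|x|)$, the map $R$ is differentiable at its fixed point $x_0$, with
\[
DR(x_0)=I-H^{-1}P.
\]
By the chain rule this matrix is idempotent. Therefore the symmetric matrix $H^{-1/2}PH^{-1/2}$ is an orthogonal projection, and so $P\le H$. On the other hand $A_0:P=f_0=A_0:H$, which forces $P=H$. Thus $P$ is positive definite, and $w>0$ in a punctured neighborhood of $x_0$. So $x_0$ is an isolated point of $\Lambda$, a contradiction.
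\end{proof}

\subsection{Global regularity of the free boundary}

We come to the main result.

\begin{theorem}\label{t:main}
Let $n\ge3$, let {\rm(H1)--(H3)} hold, and let $u$ be the solution of \eqref{e:pb}. Then $u\in C^{1,1}_{loc}(\Om)$, and:
\begin{itemize}
\item[(i)] $\Sing(u)=\emptyset$, and $\Gamma$ is a compact $C^\infty$ hypersurface. It is analytic if $\psi$ is analytic in $\Om$ and $F$ is analytic in $\Rn\setminus\{0\}$.
\item[(ii)] $\Lambda$ is diffeomorphic to a closed ball, and hence $\Gamma$ is diffeomorphic to $\mathbb S^{n-1}$.
\item[(iii)] In $\Om\setminus\Lambda$ the function $u$ is smooth, and its Hessian has $n-1$ negative eigenvalues and a positive one. The map $\nabla u$ is a diffeomorphism of $\Om\setminus\Lambda$ onto an open subset of $\nabla\psi(\Lambda)$.
\end{itemize}
\end{theorem}

\begin{remark}
For $F(\xi)=\sqrt{1+|\xi|^2}$ the theorem says that the graph of least area leaves the obstacle along a single smooth sphere. The free part of the graph is a minimal hypersurface with nowhere vanishing Gauss--Kronecker curvature and injective Gauss map.
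\end{remark}

\begin{remark}
The theorem applies to all the obstacles $\psi-t$ with $0\le t<\max\psi$. Thus, as the obstacle is lowered, the coincidence set neither splits nor develops a singularity before it shrinks to a point.
\end{remark}

We first treat smooth triples, by the method of continuity.

\begin{lemma}\label{l:smooth}
For every smooth triple, $D^2u$ is Lorentzian in $N$, $\Sing(u)=\emptyset$, and $\Lambda$ is diffeomorphic to a closed ball.
\end{lemma}

\begin{proof}
We begin with three facts valid for all smooth triples.
\begin{itemize}
\item[(a)] If $D^2u$ is Lorentzian in $N$, then $\Sing(u)=\emptyset$. This follows from Propositions~\ref{p:deg} and~\ref{p:retr}.
\item[(b)] $D^2u$ is Lorentzian on $\de\Om$. Indeed, its restriction to a tangent hyperplane is $-|\nabla u|$ times the second fundamental form of $\de\Om$, and $\nabla u\ne0$ there.
\item[(c)] $N$ is connected. Indeed, $w$ is a subsolution, so the closure of each component of $N$ meets $\de\Om$; and $N$ contains a connected inner neighborhood of $\de\Om$.
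\end{itemize}

Choose the origin so that $\psi(0)>0$, and radii such that $B_{r_0}\Subset\Om\subset B_{r_1}$. For $\tau\in[0,1]$ set
\[
F^\tau:=(1-\tau)|\xi|^2+\tau F,\qquad\Om^\tau:=(1-\tau)B_{r_1}+\tau\Om,\qquad\psi^\tau:=(1-\tau)(r_0^2-|x|^2)+\tau\psi .
\]
The Minkowski sums $\Om^\tau$ form a smooth family of smooth uniformly convex domains containing $\Om$. Moreover $\psi^\tau(0)>0$, and $\psi^\tau<0$ outside $\Om$. So these are smooth triples. Let $J$ be the set of $\tau$ for which $D^2u^\tau$ is Lorentzian in $N^\tau$.

For $\tau=0$ the solution is explicit. It equals $r_0^2-|x|^2$ for $|x|\le a$, and $\frac{2a^n}{n-2}(|x|^{2-n}-r_1^{2-n})$ for $a\le|x|\le r_1$, where $a\in(0,r_0)$ is chosen to make it continuous. Hence $0\in J$, and $\Lambda^0$ is a ball.

Let $\tau_k\to\tau$. We index by $k$ the objects belonging to $\tau_k$, and leave those belonging to $\tau$ without an index. The triples converge regularly on the whole limit domain. Also, $u_k$ solves \eqref{e:free} in an inner neighborhood of $\de\Om_k$ of fixed width. By the boundary estimates of \cite[Chapters~6 and~13]{GT}, it is bounded in $C^3$ in a smaller such neighborhood, uniformly in $k$.

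\emph{$J$ is closed.} If $\tau_k\in J$ for all $k$, then $\tau\in J$ by (b), (c) and Corollary~\ref{c:hur}.

\emph{$J$ is open.} Let $\tau\in J$, and suppose that $D^2u_k(x_k)$ is not Lorentzian for some $x_k\in N_k$. Along a subsequence $x_k\to x_0$, and $x_0\notin\inter\Lambda$ by \eqref{e:nondeg}. If $x_0$ lies in $N$ or on the boundary of the domain, then $D^2u_k(x_k)\to D^2u(x_0)$, which is Lorentzian by assumption or by (b). If $x_0\in\Gamma$, then $x_0$ is regular by (a), and $D^2u_k(x_k)$ tends to a Lorentzian matrix by Lemma~\ref{l:stab}(ii). Lorentzian matrices form an open set, so both cases are impossible.

Thus $J=[0,1]$. By (a) and Lemma~\ref{l:stab}(iii), the diffeomorphism type of $\Lambda^\tau$ is locally constant in $\tau$. Hence $\Lambda^1$ is diffeomorphic to a closed ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider the approximations \eqref{e:approx}. By Lemma~\ref{l:smooth}, Proposition~\ref{p:deg} applies to each of them. Let $x_*$ be the maximum point of $\psi$. We claim that the convergence is regular on $O:=\Om\setminus\{x_*\}$. The gradients $\nabla u_k$ are uniformly bounded, and $F_k\to F$ smoothly away from $0$. So it suffices to bound $|\nabla u_k|$ from below on each $O'\Subset O$.

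On $O'\cap\Lambda_k$ we have $|\nabla u_k|=|\nabla\psi_k|\ge c$. To treat $O'\cap N_k$, observe that the measure $D^2F$ has no atom at $0$, since $\Delta F(B_r)\le Cr^{n-1}$. The inequality in (H2) is linear in $F$, and with a smaller constant it holds on any bounded set. Hence $D^2F_k\ge c\,\Delta F_k\,I$ on bounded sets, with $c$ independent of $k$. By \eqref{e:pde}, $u_k$ is therefore a nonnegative supersolution of the operator $(\tr A_k)^{-1}A_k:D^2$, whose ellipticity constants do not depend on $k$. Since $u_k\ge\psi_k\ge c$ near $x_*$, the weak Harnack inequality \cite[Theorem~9.22]{GT} gives $u_k\ge c$ on $O'$. Now \eqref{e:grad} proves the claim.

By \eqref{e:ball} and \eqref{e:incl} for $u_k$, we have $B_{\rho/2}\subset\nabla\psi_k(\Lambda_k)$ for large $k$. As $\nabla\psi_k$ is injective, a fixed ball centered at $x_*$ lies in $\Lambda_k$ for all large $k$, and hence in $\Lambda$. It follows that $\Gamma\subset O$, that $u\in C^{1,1}_{loc}(\Om)$, and that $u_k\to u$ in $C^1_{loc}(\Om)$ and in $C^\infty_{loc}(N)$. Since $\nabla\psi\neq0$ on $\Gamma$, Theorem~\ref{t:dich} applies at every point of $\Gamma$.

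Let $x\in\Om$. Then $\nabla u_k(x)=\nabla\psi_k(z_k)$ for some $z_k\in\Lambda_k$. A subsequence of $(z_k)$ converges to a point $z\in\Lambda$, and $\nabla u(x)=\nabla\psi(z)$. Thus \eqref{e:incl} holds for $u$, and Proposition~\ref{p:retr} gives $\Sing(u)=\emptyset$. The remaining assertions of (i) follow from Lemma~\ref{l:stab}(ii) and \cite{KN}. Item (ii) follows from Lemma~\ref{l:stab}(iii) and Lemma~\ref{l:smooth}.

By (ii), the set $N$ is connected. By Lemma~\ref{l:stab}(ii), $D^2u$ is Lorentzian at the points of $N$ close to $\Gamma$. Hence it is Lorentzian in all of $N$, by Corollary~\ref{c:hur}. So $\nabla u$ is a local diffeomorphism on $N$. If it took the same value at two points of $N$, the inverse function theorem would show that $\nabla u_k$ takes this value twice in $N_k$ for large $k$, contrary to Proposition~\ref{p:deg}. This proves (iii).
\end{proof}

\section{Strictly convex energies}\label{s:cvx}

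We now assume only (H1). The integrand may be degenerate or nondifferentiable, and the obstacle may have edges and flat faces, so no regularity of $\Gamma$ can be expected. The topological conclusion survives in the following form. A compact subset of $\Rn$ is \emph{cellular} if it is the intersection of closed topological $n$-balls $D_j$ with $D_{j+1}\subset\inter D_j$. Such a set is connected, and its complement is homeomorphic to $\Rn\setminus\{0\}$ \cite{Br}.

\begin{theorem}\label{t:cell}
Let $n\ge3$ and let {\rm(H1)} hold. Then the coincidence set of the solution of \eqref{e:pb} is cellular, and the balls $D_j$ can be taken smooth.
\end{theorem}

\begin{proof}
Consider first a smooth triple. By Lemma~\ref{l:smooth} and Propositions~\ref{p:deg} and~\ref{p:retr}, $w$ has no critical points in $N$. Hence the sets $\{w\le t\}$, $0<t<\min_{\de\Om}w$, are mutually diffeomorphic. By Lemma~\ref{l:stab}(ii), $w$ is $C^2$ up to $\Gamma$ from the side of $N$, with positive second normal derivative. So for small $t$ the level set $\{w=t\}$ is a smooth normal graph over $\Gamma$. All these sublevel sets are therefore diffeomorphic to $\Lambda$, that is, to a closed ball.

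In the general case we use the approximations \eqref{e:approx}. Put $t_0:=-\max_{\de\Om}\psi>0$, so that $w\ge t_0$ outside $\Om$, and let $\eps_j:=4^{-j}t_0$ for $j\ge1$. By Lemma~\ref{l:conv} there is $k=k(j)$ such that $|w_k-w|<\eps_j/2$ on $\overline{\Om_k}$. Then $w_k>\eps_j$ on $\de\Om_k$, so
\[
D_j:=\{x\in\Om_k:\ w_k(x)\le\eps_j\}
\]
is a smooth closed ball. It satisfies
\[
\{w\le\eps_j/2\}\subset\inter D_j,\qquad D_j\subset\{w<3\eps_j/2\}.
\]
Hence $D_{j+1}\subset\inter D_j$ and $\bigcap_jD_j=\Lambda$.
\end{proof}

\subsection{Thin obstacles}

Since edges are allowed, Theorem~\ref{t:cell} also covers obstacles supported on the hyperplane $\Pi:=\{x_n=0\}$, and in particular the thin obstacle problem for the area functional. We refer to \cite{FS} for the local theory in the case of a flat thin obstacle. Here we take the existence of a Lipschitz solution as an assumption, and we write $x=(x',x_n)$.

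\begin{corollary}
Let $F$ and $\Om$ be as in {\rm(H1)}. Let $\varphi:\Pi\to\R$ be concave, negative on $\Pi\cap\de\Om$ and positive somewhere in $\Pi\cap\Om$. Suppose that $u$ minimizes $\int_\Om F(\nabla v)\,dx$ among the Lipschitz functions $v$ with $v=0$ on $\de\Om$ and $v\ge\varphi$ on $\Pi\cap\Om$. Then $\{x\in\Pi\cap\Om:u(x)=\varphi(x)\}$ is cellular in $\Rn$, and in particular connected.
\end{corollary}

\begin{proof}
Extend $u$ by zero. By concavity $\varphi<0$ on $\Pi\setminus\Om$, so $u\ge\varphi$ on all of $\Pi$. Fix $L>\Lip u$ and set $\psi(x):=\varphi(x',0)-L|x_n|$. Then $\psi$ is concave, $\psi=\varphi$ on $\Pi$, and $\psi<u$ outside $\Pi$. Thus (H1) holds and $u\in\K_\psi$. Every element of $\K_\psi$ is admissible for the thin problem, so $u$ solves \eqref{e:pb}. The two coincidence sets are equal, and Theorem~\ref{t:cell} applies.
\end{proof}

\begin{thebibliography}{99}

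\bibitem{BCGM} Barr\'e, J.; Chiron, D.; Goudon, T.; Masmoudi, N.,
From Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems to incompressible Euler equations: the case with finite charge. arXiv:1502.07890.

\bibitem{Br} Brown, M.,
A proof of the generalized Schoenflies theorem. Bull. Amer. Math. Soc. 66 (1960), 74--76.

\bibitem{Ca77} Caffarelli, L.A.,
The regularity of free boundaries in higher dimensions. Acta Math. 139 (1977), 155--184.

\bibitem{Ca98} Caffarelli, L.A.,
The obstacle problem revisited. J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CF} Caffarelli, L.A.; Friedman, A.,
Convexity of solutions of semilinear elliptic equations. Duke Math. J. 52 (1985), 431--456.

\bibitem{CS} Caffarelli, L.A.; Spruck, J.,
Convexity properties of solutions to some classical variational problems. Comm. Partial Differential Equations 7 (1982), 1337--1379.

\bibitem{FRS} Figalli, A.; Ros-Oton, X.; Serra, J.,
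Generic regularity of free boundaries for the obstacle problem. Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020), 181--292.

\bibitem{FGS15} Focardi, M.; Gelli, M.S.; Spadaro, E.,
Monotonicity formulas for obstacle problems with Lipschitz coefficients. Calc. Var. Partial Differential Equations 54 (2015), 1547--1573.

\bibitem{FGS17} Focardi, M.; Geraci, F.; Spadaro, E.,
The classical obstacle problem for nonlinear variational energies. Nonlinear Anal. 154 (2017), 71--87.

\bibitem{FS} Focardi, M.; Spadaro, E.,
How a minimal surface leaves a thin obstacle. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 1017--1046.

\bibitem{GT} Gilbarg, D.; Trudinger, N.S.,
Elliptic partial differential equations of second order. Springer, Berlin, 2001.

\bibitem{GW} Gleason, S.; Wolff, T.,
Lewy's harmonic gradient maps in higher dimensions. Comm. Partial Differential Equations 16 (1991), 1925--1968.

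\bibitem{Kim} Kim, S.,
Generic regularity for the classical obstacle problem in dimension five. arXiv:2611.39276.

\bibitem{Ki73} Kinderlehrer, D.,
How a minimal surface leaves an obstacle. Acta Math. 130 (1973), 221--242.

\bibitem{Ki78} Kinderlehrer, D.,
Variational inequalities and free boundary problems. Bull. Amer. Math. Soc. 84 (1978), 7--26.

\bibitem{KN} Kinderlehrer, D.; Nirenberg, L.,
Regularity in free boundary problems. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.

\bibitem{KS} Kinderlehrer, D.; Stampacchia, G.,
An introduction to variational inequalities and their applications. Academic Press, New York, 1980.

\bibitem{KL} Korevaar, N.J.; Lewis, J.L.,
Convex solutions of certain elliptic equations have constant rank Hessians. Arch. Ration. Mech. Anal. 97 (1987), 19--32.

\bibitem{Ku} Kulczycki, T.,
On concavity of solution of Dirichlet problem for the equation $(-\Delta)^{1/2}\varphi=1$ in a convex planar region. arXiv:1405.3846.

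\bibitem{Le} Lewy, H.,
On the non-vanishing of the Jacobian of a homeomorphism by harmonic gradients. Ann. of Math. (2) 88 (1968), 518--529.

\bibitem{LS} Lewy, H.; Stampacchia, G.,
On the regularity of the solution of a variational inequality. Comm. Pure Appl. Math. 22 (1969), 153--188.

\bibitem{LLM} Li, J.; Liu, Y.; Ma, X.-N.,
A local Lewy theorem for $p$-harmonic function with non-zero gradient in $\R^3$. arXiv:2608.08810.

\bibitem{LiShi} Li, J.; Shi, S.,
Strict concavity of the torsion function for the restricted half-Laplacian in bounded convex domains. arXiv:2608.19586.

\bibitem{LiuShi} Liu, D.; Shi, S.,
Lewy-type nondegeneracy for gradient-dependent elliptic equations and global gradient diffeomorphisms on convex rings. arXiv:2609.14280.

\bibitem{Mo} Monneau, R.,
On the number of singularities for the obstacle problem in two dimensions. J. Geom. Anal. 13 (2003), 359--389.

\bibitem{PSU} Petrosyan, A.; Shahgholian, H.; Uraltseva, N.,
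Regularity of free boundaries in obstacle-type problems. Graduate Studies in Mathematics 136, American Mathematical Society, Providence, 2012.

\bibitem{Sa} Sakaguchi, S.,
Star shaped coincidence sets in the obstacle problem. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 11 (1984), 123--128.

\bibitem{Sc} Schaeffer, D.G.,
Some examples of singularities in a free boundary. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 133--144.

\bibitem{We} Weiss, G.S.,
A homogeneity improvement approach to the obstacle problem. Invent. Math. 138 (1999), 23--50.

\end{thebibliography}
\end{document}
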